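# The centres of the reduced enveloping algebras of $\mathfrak{gl}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimension of the centre of every reduced enveloping algebra $U_\chi(\mathfrak{gl}_n)$, and of each of its blocks, over a field of large positive characteristic $p$. If $\chi$ lies in the sheet labelled by a partition $\nu$ of $n$, then the centre has dimension $\prod_i\frac{1}{\nu_i+1}\binom{(\nu_i+1)p}{\nu_i}$. It follows that the centres form a vector bundle over each sheet. The same formula holds for restricted finite $W$-algebras. The main step bounds the centre by the cohomology of certain smooth open subsets of nilpotent Hessenberg varieties.

## 1. Introduction

**1.1** The centre of the enveloping algebra of a reductive Lie algebra $\mathfrak g$ in positive characteristic has been understood since the work of Veldkamp [Ve72]. Simple modules are studied through the reduced enveloping algebras $U_\chi(\mathfrak g)$, and much less is known about the centres of these quotients. Mirković and Rumynin [MR99] showed that for regular $\chi$ every central element of $U_\chi(\mathfrak g)$ comes from the centre of $U(\mathfrak g)$. Premet noticed that this fails for $\chi=0$ (see [BG01]), and Topley [To16] proved that it fails whenever $\chi$ is not regular.

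The Morita theorems of Premet [Pr02] and Topley [To15] carry the problem over to the finite dimensional central reductions of modular finite $W$-algebras. The centres of the $W$-algebras themselves are treated in [SZ17].

In this paper we count the missing central elements for $\mathfrak{gl}_n$, for every $\chi$ and in every block. We also show where they come from: each is the specialisation of a central element defined along the sheet through $\chi$.

**1.2** Let $\Bbbk$ be an algebraically closed field of characteristic $p>0$. Put $\mathfrak g_\Bbbk=\mathfrak{gl}_n(\Bbbk)$ and identify it with its dual by the trace form.

For each eigenvalue of $\chi\in\mathfrak g_\Bbbk^*$, draw the Young diagram whose rows are the sizes of the Jordan blocks. The column lengths of all these diagrams form a partition $\nu$ of $n$, which we call the *sheet type* of $\chi$. The elements of a given sheet type form a sheet $\mathcal S_\nu$.

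The sheet type of a semisimple element lists its eigenvalue multiplicities. A nilpotent element of Jordan type $\mu$ has sheet type $\mu^t$, and the regular elements have sheet type $(1^n)$. We put
$$
c_p(\nu):=\prod_i\frac{1}{\nu_i+1}\binom{(\nu_i+1)p}{\nu_i},\qquad
d(\nu):=\frac{n!}{\prod_i\nu_i!}\prod_i(\nu_i+1)^{\nu_i-1}.
$$

**1.3** When $\chi$ is nilpotent, the Harish-Chandra characters of simple $U_\chi(\mathfrak g_\Bbbk)$-modules are multisets of $n$ elements of $\mathbb F_p$. These elements are the entries of $\lambda+(n-1,\dots,1,0)$ for an integral weight $\lambda$. We record such a multiset by its multiplicities $\mathbf m=(m_c)_{c\in\mathbb F_p}$. This gives
$$U_\chi(\mathfrak g_\Bbbk)=\prod_{\mathbf m}U_{\chi,\mathbf m},$$
which is the block decomposition [BG01]. A block is *regular* if every $m_c\le1$. Our main result is the following.

**Theorem 1.1.** *For each $n$ there is an integer $\Pi(n)$ such that the following hold whenever $p>\Pi(n)$ and $\chi\in\mathcal S_\nu$.*

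1. *The centre of $U_\chi(\mathfrak g_\Bbbk)$ has dimension $c_p(\nu)$.*
2. *If $\chi$ is nilpotent then*
$$\dim Z(U_{\chi,\mathbf m})=\sum_{(k_{ic})}\ \prod_i\left(\frac1{\nu_i+1}\prod_{c\in\mathbb F_p}\binom{\nu_i+1}{k_{ic}}\right),$$
*where the sum is over matrices of non-negative integers with row sums $\nu_i$ and column sums $m_c$. In particular, the centre of a regular block has dimension $d(\nu)$.*

For example, the centres of the regular blocks for $\mathfrak{gl}_4$ have these dimensions.

| Jordan type of $\chi$ | $(4)$ | $(3,1)$ | $(2,2)$ | $(2,1,1)$ | $(1^4)$ |
|---|---|---|---|---|---|
| dimension | 24 | 36 | 54 | 64 | 125 |

*Remark 1.2.* The bound $\Pi(n)$ arises from reduction modulo $p$, and our proof does not make it explicit. We conjecture that the theorem holds for every prime.

**1.4** The closest earlier work concerns the quantum analogue of the case $\chi=0$. Lachowska and Qi [LQ16, LQ17] conjectured that the centre of the small quantum group is governed by diagonal coinvariants. For $\mathfrak{sl}_n$ at a $p$th root of unity they predict the dimension $c_p((n))/p$. Bezrukavnikov, Boixeda Alvarez, Shan and Vasserot [BBSV22] obtained the corresponding lower bound from an affine Springer fibre; see also [BL21].

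Our subject is the dependence on $\chi$. We know of no earlier general formula, even a conjectural one, for the nilpotent orbits between the zero orbit and the regular orbit.

The proof borrows several ideas.

- The link between Hochschild homology and commuting pairs is familiar from coherent Springer theory [BCHN24]. We combine it with theorems of Ginzburg [Gi12] and Haiman [Ha01, Ha02].
- The filtration of Section 6 comes from [GKM04, GKM06]. It was related to diagonal coinvariants and to open subsets of regular semisimple Hessenberg varieties by Carlsson–Oblomkov [CO18] and Carlsson–Mellit [CM21].
- The tuples of parking functions counted by $d(\nu)$ appear in [HMZ12].

The new step, in Section 5, places those open subsets in a smooth family over all of $\mathfrak{gl}_n$. The fibre over a nilpotent matrix of Jordan type $\nu$ then controls the centre at a $p$-character of Jordan type $\nu^t$.

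**1.5** Section 2 expresses the dimension of the centre as a fibre of a Hodge cohomology module. Sections 3–6 take place over $\mathbb C$. In Section 3 we describe that module in terms of commuting matrices. In Section 4 we bound its fibres from below and reduce the upper bound to a question about a subspace arrangement. Sections 5 and 6 answer that question. The main theorem is proved in Section 7, and Section 8 gives the consequences for sheets and finite $W$-algebras.

## 2. Reduced enveloping algebras

**2.1** We use two classical facts, for which see [KW71, FP88].

First, $U_\chi(\mathfrak g_\Bbbk)$ is Morita equivalent to $\bigotimes_jU_{\chi_j}(\mathfrak{gl}_{n_j})$. Here the $n_j$ are the dimensions of the generalised eigenspaces of $\chi$, and $\chi_j$ is the nilpotent part of $\chi$ on the $j$th of them. Since $c_p(\nu)$ is a product over the parts of $\nu$, it suffices to prove Theorem 1.1 for nilpotent $\chi$.

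Second, $U_\chi(\mathfrak g_\Bbbk)$ is a symmetric algebra. Hence the centre of each block $\Lambda$ is dual to its cocentre $\Lambda/[\Lambda,\Lambda]$. The cocentre is easier to handle because it commutes with base change.

**2.2** Let $P\subseteq G=GL_n$ be the block upper triangular subgroup with block sizes $\mathbf m$. Write $\mathfrak p$ for its Lie algebra and $W_P\subseteq W=S_n$ for its Weyl group. The scheme $\widetilde{\mathfrak g}_P=G\times^P\mathfrak p$ is smooth over $\mathbb Z$ and projective over $\mathfrak{gl}_n$. For a field $K$ put
$$\mathcal C_{P,K}:=\bigoplus_iH^i(\widetilde{\mathfrak g}_{P,K},\Omega^i).$$
This is a finitely generated $K[\mathfrak{gl}_n]$-module. We write $\mathcal C_{P,K}(X)$ for its fibre at a matrix $X$, and $e_\mu$ for the nilpotent Jordan matrix of type $\mu$.

**Proposition 2.1.** *Suppose that $p>\max(n^2,2)$ and that $H^i(\widetilde{\mathfrak g}_{P,\Bbbk},\Omega^j)=0$ for $i>j$. If $\chi=e_\mu$ then $\dim Z(U_{\chi,\mathbf m})=\dim\mathcal C_{P,\Bbbk}(e_\mu)$.*

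*Proof.* Everything is defined over $\mathbb F_p$, so we suppress Frobenius twists and identify the $p$-centre $Z_0$ with $\Bbbk[\mathfrak g_\Bbbk]$. Let $S$ be its completion at $\chi$. Let $\widehat U$ be the direct factor of $U(\mathfrak g_\Bbbk)\otimes_{Z_0}S$ whose special fibre is $U_{\chi,\mathbf m}$. Write $\mathcal X=\widetilde{\mathfrak g}_{P,\Bbbk}$, and $\mathcal X_S$ for its base change to $S$.

We apply the singular localisation theorem [BMR06, Chapter 1]. It gives a split Azumaya algebra on the formal neighbourhood of the fibre of $\mathcal X$ over $\chi$, with derived global sections $\widehat U$. It also says that derived global sections is an equivalence on complexes supported on that fibre.

By Grothendieck's existence theorem, a splitting bundle comes from a vector bundle on $\mathcal X_S$. This bundle has derived endomorphism algebra $\widehat U$, and it generates the derived category by Nakayama's lemma. Morita invariance and base change for derived Hochschild homology (see [BFN10]) now give
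$$
HH(\widehat U/S)\simeq HH(\mathcal X_S/S)\simeq\Bigl(HH(\mathcal X/\Bbbk)\otimes^L_{HH(Z_0/\Bbbk)}Z_0\Bigr)\otimes_{Z_0}S.
$$

As $p>\dim\mathcal X$, the Hochschild–Kostant–Rosenberg theorem [Ye02] identifies $HH(\mathcal X/\Bbbk)$ with $\bigoplus_jR\Gamma(\mathcal X,\Omega^j)[j]$. By hypothesis this has no positive cohomology. Since $HH_0(Z_0/\Bbbk)=Z_0$, taking degree zero yields
$$\widehat U/[\widehat U,\widehat U]\cong\mathcal C_{P,\Bbbk}\otimes_{Z_0}S.$$
Pass to the special fibre and apply (2.1). ∎

## 3. Commuting matrices and Hodge cohomology

**3.1** From here to the end of Section 6 we work over $\mathbb C$. Put $V=\mathbb C^n$, $G=GL(V)$ and $\mathfrak g=\mathfrak{gl}(V)$. For a section $\sigma$ of a vector bundle $\mathcal V$, let $\mathcal K(\mathcal V,\sigma)$ be the Koszul complex, placed in non-positive degrees.

Let $\mathfrak Y_P=G\times^P(\mathfrak p\times\mathfrak p)$ be the variety of partial flags together with two matrices $X,Y$ preserving the flag. For the Borel subgroup $B$, the diagonal entries of $X$ and $Y$ give functions $x_1,\dots,x_n$ and $y_1,\dots,y_n$ on $\mathfrak Y_B$. The commutator $[X,Y]$ is then a section of the bundle $\mathfrak n$ of nilradicals.

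The *isospectral commuting variety* $\mathfrak X\subseteq\mathfrak g^2\times\mathbb C^{2n}$ is the reduced variety of commuting pairs with an ordering $(x_i,y_i)$ of their joint eigenvalues. It is irreducible. Ginzburg [Gi12] proved that $R\Gamma(\mathfrak Y_B,\mathcal K(\mathfrak n,[X,Y]))$ is concentrated in degree zero, where it equals the coordinate ring $R$ of the normalisation of $\mathfrak X$.

We need the following supplement, which we prove in (3.2)–(3.4).

**Proposition 3.1.** *The algebra $R$ is generated by the $x_i$, the $y_i$ and the entries of $X$ and $Y$. Thus $R=\mathbb C[\mathfrak X]$.*

**3.2** Let $\mathbb H_l$ be the Hilbert scheme of $l$ points in the plane, and let $\mathbb X_l\subseteq\mathbb H_l\times\mathbb C^{2l}$ be the isospectral Hilbert scheme. Let $\mathbb H_{l-1,l}$ be the nested Hilbert scheme, which has dimension $2l$. We use three results of Haiman.

- **(H1)** The map $\mathbb X_l\to\mathbb H_l$ is finite and flat. The direct image $\mathcal P_l$ of $\mathcal O_{\mathbb X_l}$ has the regular representation of $S_l$ as every fibre [Ha01].
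- **(H2)** The scheme $\mathbb X_{l-1,l}=\mathbb H_{l-1,l}\times_{\mathbb H_{l-1}}\mathbb X_{l-1}$ is reduced, and its natural map $g$ to $\mathbb X_l$ satisfies $Rg_*\mathcal O=\mathcal O$ [Ha01, §3].
- **(H3)** The functor $\Phi=R\Gamma(\mathcal P_l\otimes-)$ is an equivalence from $D^b(\mathbb H_l)$ to the bounded derived category of finitely generated $\mathbb C[\mathbb C^{2l}]\rtimes S_l$-modules [BKR01, Ha02].

**3.3** Let $\mathbb M_m$ be the smooth variety of $m$-dimensional modules $E$ over the free algebra $\mathbb C\langle X,Y\rangle$, equipped with a cyclic vector. The equation $[X,Y]=0$ cuts out $\mathbb H_m$.

Let $\mathbb M_m^k$ parametrise such modules together with a chain of submodules $E_1\subset\dots\subset E_k$, where $\dim E_i=i$. It is projective over $\mathbb M_m$. Writing $X$ and $Y$ in block triangular form shows that the map $\mathbb M_m^k\to\mathbb M_{m-k}$, $E\mapsto E/E_k$, is smooth. Put
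$$Z_k:=\mathbb M_m^k\times_{\mathbb M_{m-k}}\mathbb X_{m-k}.$$

On $Z_k$ the commutator is a section of the bundle $\mathfrak u_k$ of endomorphisms which send $E$ into $E_k$ and each $E_i$ into $E_{i-1}$. Put $\mathcal K_k=\mathcal K(\mathfrak u_k,[X,Y])$. Appending the eigenvalues on $E_k/E_{k-1},\dots,E_1$ to the $m-k$ ordered points gives a projective map $r_k:Z_k\to\mathbb M_m\times\mathbb C^{2m}$.

**Lemma 3.2.** *There is an isomorphism $Rr_{k*}\mathcal K_k\cong\mathcal O_{\mathbb X_m}$ preserving the section $1$.*

*Proof.* This is clear for $k=0$. To pass from $k$ to $k+1$, put $l=m-k$ and $Z'=\mathbb M_l^1\times_{\mathbb M_{l-1}}\mathbb X_{l-1}$.

The scheme $Z'$ is smooth of relative dimension $l+1$ over $\mathbb X_{l-1}$. By (H1) it is Cohen–Macaulay of dimension $3l-1$. On it the commutator is a section of a bundle of rank $l-1$, with zero scheme $\mathbb X_{l-1,l}$ of dimension $2l$. So this section is regular.

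Now $Z_{k+1}=\mathbb M_m^k\times_{\mathbb M_l}Z'$ is smooth over $Z'$. The regular section pulls back to the image of $[X,Y]$ in $\mathfrak u_{k+1}/\mathfrak u_k$, whose zero scheme is $Z''=\mathbb M_m^k\times_{\mathbb M_l}\mathbb X_{l-1,l}$. Hence restriction gives a quasi-isomorphism from $\mathcal K_{k+1}$ to $\mathcal K(\mathfrak u_k|_{Z''},[X,Y])$.

The latter complex is the pullback of $\mathcal K_k$ along $Z''\to Z_k$, which is a flat base change of $g$. Apply (H2) and the projection formula. ∎

**3.4** *Proof of Proposition 3.1.* By the graded Nakayama lemma, it suffices to show that the fibre $R_0$ of $R$ at the origin of $\mathfrak g^2\times\mathbb C^{2n}$ has dimension at most one.

Let $\mathfrak a$ be the ideal of the origin in the plane. Put $I=\mathfrak a^{n+1}$, and choose an ideal $J$ with $\mathfrak aI\subseteq J\subseteq I$ and $\dim I/J=n$. Let $N$ and $m=N+n$ be the colengths of $I$ and $J$.

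Consider the complex $\mathcal K(\mathfrak u_n,[X,Y])$ on $\mathbb M_m^n\times_{\mathbb M_N}\mathbb H_N$. Let $\mathcal L$ be its derived direct image on $\mathbb H_N\times\mathbb M_m\times\mathbb C^{2n}$. Let $\mathcal L'\in D^b(\mathbb H_N)$ be the derived restriction of $\mathcal L$ to $\mathbb H_N\times\{(J,0)\}$. We compute $\operatorname{Hom}(\mathcal L',\mathcal O_I)$ in two ways, where $\mathcal O_I$ is the skyscraper sheaf at $I$.

For the first computation, let $M$ be the scheme of modules $E\in\mathbb M_m$ with an $n$-dimensional submodule $E_n$ such that $E/E_n\in\mathbb H_N$. It is a closed subscheme of $\mathbb H_N\times\mathbb M_m$. Work near $(I,J)$, choose a complement to $E_n$ in $E$, and pass to the frame bundle of $E_n$.

Restricting $X$ and $Y$ to $E_n$ gives a smooth map from this frame bundle to $\mathfrak g^2$. The scheme of chains inside $E_n$ is the pullback of $\mathfrak Y_B$, and
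$$\mathfrak u_n=\mathfrak n\oplus\operatorname{Hom}(E/E_n,E_n).$$
By Ginzburg's theorem and flat base change, $\mathcal L$ is here the pullback of $R$ tensored with the Koszul complex of the off-diagonal block of $[X,Y]$. At $(I,J)$ that block vanishes, and $X,Y$ act as zero on $E_n=I/J$. So $\mathcal L$ has no positive cohomology, and $\mathcal H^0(\mathcal L)$ has fibre $R_0$ at $(I,J,0)$. Therefore
$$\operatorname{Hom}(\mathcal L',\mathcal O_I)\cong R_0^*.$$

For the second computation, (H1) and Lemma 3.2 identify $\Phi(\mathcal L')$ with the derived fibre of $\mathcal O_{\mathbb X_m}$ over $(J,0)\in\mathbb M_m\times\mathbb C^{2n}$. This has no positive cohomology. Its $H^0$ is generated over $\mathbb C[\mathbb C^{2N}]$ by the $S_N$-invariant element $1$.

A morphism from $\Phi(\mathcal L')$ to the module $\Phi(\mathcal O_I)$ is thus determined by the image of $1$. That image is an invariant vector in the regular representation of $S_N$. By (H3) we conclude that $\dim R_0\le1$. ∎

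**3.5** The group $W$ acts on $R$ by permuting the pairs $(x_i,y_i)$. Let $\overline R$ be the quotient of $R$ by the entries of $Y$. It is a $\mathbb C[\mathfrak g]$-module through $X$.

**Proposition 3.3.** *We have $H^i(\widetilde{\mathfrak g}_P,\Omega^j)=0$ for $i>j$. Moreover $\mathcal C_{P,\mathbb C}\cong\overline R^{\,W_P}$ as $\mathbb C[\mathfrak g]$-modules.*

*Proof.* Put $\mathcal E_P=R\Gamma(\mathfrak Y_P,\mathcal K(\mathfrak p,[X,Y]))$. The tangent bundle of $\widetilde{\mathfrak g}_P$ is the cokernel of the embedding
$$\mathfrak p\to\mathfrak g\oplus\mathfrak p,\qquad Y\mapsto(Y,[X,Y]).$$
The Koszul complex $\Lambda(\mathfrak g^*\oplus\mathfrak p^*)\otimes\operatorname{Sym}\mathfrak p^*$ of the transposed surjection is therefore quasi-isomorphic to $\bigoplus_j\Omega^j[j]$. Hence
$$
\mathcal E_P\otimes^L_{\mathbb C[Y]}\mathbb C\simeq\bigoplus_jR\Gamma(\widetilde{\mathfrak g}_P,\Omega^j)[j],\tag{1}
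$$
where $\mathbb C[Y]$ is the polynomial ring in the entries of $Y$. This is compatible with pullback along $\pi:\widetilde{\mathfrak g}_B\to\widetilde{\mathfrak g}_P$.

The complex $\mathcal K(\mathfrak b,[X,Y])$ has a filtration with subquotients $\mathcal K(\mathfrak n,[X,Y])\otimes\Lambda^j(\mathfrak b/\mathfrak n)^*[j]$. So $\mathcal E_B$ has no positive cohomology and $H^0(\mathcal E_B)=R$. By (1), the proposition holds for $P=B$.

The map $\pi$ is a proper, generically finite surjection of smooth varieties. Duality provides a trace $R\pi_*\Omega^j\to\Omega^j$ whose composite with pullback is multiplication by $\deg\pi$. Thus $\pi^*$ is injective on Hodge cohomology, which gives the vanishing for $P$.

By (1) and the graded Nakayama lemma, $\mathcal E_P$ has no positive cohomology. So $\mathcal C_{P,\mathbb C}$ is a quotient of $H^0(\mathcal E_P)$, and $\pi^*$ identifies it with the image of $H^0(\mathcal E_P)$ in $\overline R$. It remains to show that the image of $H^0(\mathcal E_P)$ in $R$ is $R^{W_P}$.

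Over the dense locus where $X$ is regular semisimple, an element of the image depends only on $X$, $Y$ and the partial flag. It is therefore $W_P$-invariant. Conversely, the image contains all polynomials in the entries of $X,Y$ and in the traces of $X^aY^b$ on the subquotients of the partial flag. These traces generate $\mathbb C[x,y]^{W_P}$. Averaging Proposition 3.1 over $W_P$ shows that such polynomials exhaust $R^{W_P}$. ∎

## 4. A subspace arrangement

**4.1** Introduce further variables $u_1,\dots,u_n$ and $v_1,\dots,v_n$. For $w\in W$ put
$$\Gamma_w:=\{u_{w(i)}=x_i,\ v_{w(i)}=y_i\ \text{ for all }i\}\subseteq\mathbb C^{4n}.$$
Let $\mathsf B=\mathsf B_n$ be the coordinate ring of the reduced union $\Gamma=\bigcup_w\Gamma_w$. Taking $X=\operatorname{diag}(u)$ and $Y=\operatorname{diag}(v)$ embeds $\Gamma$ in $\mathfrak X$, so $\mathsf B$ is a quotient of $R$.

Let $\mathrm{DR}_n$ be the quotient of $\mathbb C[x,y]$ by the $W$-invariants without constant term. By [Ha02] its character is
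$$w\longmapsto\operatorname{sgn}(w)(n+1)^{\operatorname{cyc}(w)-1},\tag{2}$$
where $\operatorname{cyc}(w)$ is the number of cycles of $w$. Put
$$D_\nu:=\operatorname{Ind}_{S_\nu}^{W}\bigotimes_i\mathrm{DR}_{\nu_i},$$
a module of dimension $d(\nu)$. Throughout this section $\nu=\mu^t$, and $\overline R(X)$ denotes the fibre of $\overline R$ at $X$.

**Lemma 4.1.** *The $W$-module $\overline R(e_\mu)$ contains a copy of $D_\nu$.*

*Proof.* We first show that $\mathsf B_n/(u,v)=\mathrm{DR}_n$. For an invariant $h$ we have $h(u,v)=h(x,y)$ on $\Gamma$, so $\mathsf B_n/(u,v)$ is a quotient of $\mathrm{DR}_n$. Suppose that $g(x,y)$ lies in $(u,v)\mathsf B_n$. Averaging over permutations of the pairs $(u_i,v_i)$ writes $g$ as a combination of invariants without constant term. This proves the claim.

Now let $s$ be a diagonal matrix with eigenvalue multiplicities $\nu$. Near $u=s$, the variety $\Gamma$ is a disjoint union, indexed by $W/S_\nu$, of translates of the product of the corresponding varieties for the $\nu_i$. Hence $\mathsf B/(u-s,v)\cong D_\nu$, and this is a quotient of $\overline R(s)$.

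The matrix $e_\mu$ lies in the closure of the set of conjugates of such matrices $s$. Apply semicontinuity to each isotypic component of $\overline R$. ∎

**4.2** Put $A=\mathbb C[u]\rtimes W$. It acts on $\overline{\mathsf B}:=\mathsf B/(v_1,\dots,v_n)$, where $W$ now permutes the pairs $(u_i,v_i)$ and fixes $x$ and $y$.

Let $V_\lambda$ be the irreducible $W$-module labelled by $\lambda$, with $V_{(n)}$ trivial, and order partitions by dominance.

For an ordered set partition $C=(C_1,C_2,\dots)$ of $\{1,\dots,n\}$ with $|C_i|=\mu_i$, let $\Delta_C$ be the product of the Vandermonde determinants of the $C_i$. These Specht polynomials span a copy of $V_\nu$. Let $\mathbb C[u]$ act on polynomials by differentiation, and let $E_\nu$ be the quotient of $\mathbb C[u]$ by the common annihilator of the $\Delta_C$.

The $A$-module $E_\nu$ has simple socle $V_\nu$, since its dual is generated by the $\Delta_C$. It is the cohomology ring of a Springer fibre, and as a $W$-module it is $\operatorname{Ind}_{S_\nu}^W\mathbb C$ [DP81, BG92]. In particular $V_\nu$ occurs once in $E_\nu$, and $V_\lambda$ occurs only if $\lambda\ge\nu$.

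**Lemma 4.2.** $\dim\overline R(e_\mu)\le\dim\operatorname{Hom}_A(\overline{\mathsf B},E_\nu)$.

*Proof.* A commuting pair $X,Y$ makes $(V^*)^{\otimes n}$ a $\mathbb C[u,v]$-module, with $u_i$ and $v_i$ acting on the $i$th factor by the transposes of $X$ and $Y$. Let $\delta\in(V^*)^{\otimes n}$ be the determinant.

Suppose that $\sum_jg_j(x,y)h_j(u,v)$ vanishes on $\Gamma$. We claim that
$$\sum_jg_j(x,y)\,h_j\delta=0\quad\text{in }R\otimes(V^*)^{\otimes n}.\tag{3}$$
As $R$ is reduced, it is enough to check this when $X$ and $Y$ are simultaneously diagonal. Then $\delta$ is a sum of eigenvectors for $\mathbb C[u,v]$, whose eigenvalues are the permutations of $(x_i,y_i)$. So (3) holds.

Specialise to $(X,Y)=(e_\mu,0)$. Identify the $i$th Jordan block of $V^*$ with the polynomials of degree less than $\mu_i$ under differentiation. Then $(V^*)^{\otimes n}$ is a direct sum of tensor products of such blocks. The non-zero components of $\delta$ are non-zero multiples of the $\Delta_C$. Thus $\mathbb C[u]\delta\cong E_\nu$ as a $\mathbb C[u]$-module.

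By (3), each $\varphi\in\overline R(e_\mu)^*$ defines an $A$-linear map
$$\overline{\mathsf B}\to E_\nu,\qquad g(x,y)h(u)\longmapsto\varphi(g)\,h(u).$$
This map determines $\varphi$, because $\mathbb C[x,y]\to\overline R(e_\mu)$ is surjective by Proposition 3.1. ∎

## 5. A smooth family of open Hessenberg varieties

**5.1** Fix $\mathbf a\in\mathbb Z_{\ge0}^n$ and put $b_i=a_i-i/n$. No two of the $b_i$ differ by an integer. Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $V$, and let $E_{ji}$ be the matrix unit sending $\epsilon_i$ to $\epsilon_j$. Define
$$
\mathfrak b_{\mathbf a}=\langle E_{ji}:b_j\le b_i\rangle,\qquad
\mathfrak h_{\mathbf a}=\langle E_{ji}:b_j\le b_i+1\rangle,\qquad
V_{\mathbf a}=\langle\epsilon_i:a_i=0\rangle.
$$
The first space is the Lie algebra of a Borel subgroup $B_{\mathbf a}$, which preserves the other two. If $a_j=0$ then $b_j<0\le b_i+1$ for every $i$. Hence
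$$\operatorname{Hom}(V,V_{\mathbf a})\subseteq\mathfrak h_{\mathbf a}.\tag{4}$$

For $X\in\mathfrak g$ we have the Hessenberg variety
$$\operatorname{Hess}_{\mathbf a}(X)=\{gB_{\mathbf a}\in G/B_{\mathbf a}:g^{-1}Xg\in\mathfrak h_{\mathbf a}\}.$$
Let $\operatorname{Hess}^\circ_{\mathbf a}(X)$ be the open subset on which $gV_{\mathbf a}$ generates $V$ as a $\mathbb C[X]$-module. These subsets are the fibres of a map $f:Z\to\mathfrak g$, where $Z$ is open in $G\times^{B_{\mathbf a}}\mathfrak h_{\mathbf a}$. We allow $Z$ to be empty.

**Lemma 5.1.** *The map $f$ is smooth.*

*Proof.* At a point $(1,X)$ the image of the differential is $[\mathfrak g,X]+\mathfrak h_{\mathbf a}$. A matrix $Y$ orthogonal to this space commutes with $X$, and it kills $V_{\mathbf a}$ by (4). Since $V_{\mathbf a}$ generates $V$, we have $Y=0$. ∎

**5.2** The next lemma is a variant of Tymoczko's paving theorem [Ty06].

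**Lemma 5.2.** *The variety $\operatorname{Hess}^\circ_{\mathbf a}(e_\lambda)$ is paved by affine spaces. If $N_{\mathbf a}(\lambda)$ is the number of cells, then $\sum_{\mathbf a}N_{\mathbf a}(\lambda)=d(\lambda)$.*

*Proof.* Choose a Jordan basis $\xi_{r,c}$, with $1\le c\le\lambda_r$ and $e_\lambda\xi_{r,c}=\xi_{r,c+1}$. Let $\mathbb C^\times$ act on $\xi_{r,c}$ with weight $nc+r$. These weights are distinct, and the action rescales $e_\lambda$.

Generation means that $gV_{\mathbf a}+\operatorname{im}e_\lambda=V$. Since $\operatorname{im}e_\lambda$ is spanned by the basis vectors of largest weight, this condition is constant on each attracting Schubert cell. So every point of the smooth variety $\operatorname{Hess}^\circ_{\mathbf a}(e_\lambda)$ has a limit in that variety as $t\to0$, and there are finitely many fixed points. The Białynicki-Birula decomposition gives the paving.

A fixed point is a bijective labelling $i(r,c)\in\{1,\dots,n\}$ of the Jordan basis such that
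$$a_{i(r,1)}=0,\qquad b_{i(r,c+1)}\le b_{i(r,c)}+1.$$
Thus along each row the numbers $a_i$ start at zero and rise by at most one at each step, and a rise by one requires the label to increase. This is the labelled Dyck path description of a parking function.

There are $(l+1)^{l-1}$ parking functions on a given set of $l$ labels. Summing over $\mathbf a$ and over the distributions of labels among the rows gives $d(\lambda)$. ∎

**5.3** All cohomology has complex coefficients. For a smooth variety, the *pure part* of $H^i$ means its subspace of weight $i$. Restriction to an open subset is surjective on pure parts [De74]. We use the same terminology for equivariant cohomology, by way of finite dimensional approximations.

Put $\widetilde Z=Z\times_{\mathfrak g}\widetilde{\mathfrak g}_B$, and let $\widetilde Z_z$ be the locus where the ordered eigenvalues equal $z\in\mathbb C^n$. The diagonal characters of $B_{\mathbf a}$ and of $B$ give Chern classes in $H^2_G(\widetilde Z)$. We call them $x_i$ and $u_i$ respectively.

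**Lemma 5.3.**

1. *Each $\widetilde Z_z$ is smooth, and the pure part of $H^*_G(\widetilde Z_z)$ is the image of $\mathbb C[x,u]$.*
2. *Restriction $H_G^*(\widetilde Z)\to H_G^*(\widetilde Z_0)$ is an isomorphism.*

*Proof.* Write $\widetilde Z=G\times^{B_{\mathbf a}}\mathcal T$. Here $\mathcal T$ consists of the matrices $X\in\mathfrak h_{\mathbf a}$ under which $V_{\mathbf a}$ generates $V$, together with an $X$-stable full flag $F$.

The generation condition depends only on the induced map $\overline X:V\to V/V_{\mathbf a}$. These maps $\overline X$ form an open subset $\Sigma$ of the $B_{\mathbf a}$-module $\mathfrak h_{\mathbf a}/\operatorname{Hom}(V,V_{\mathbf a})$. Generation implies that $\overline X-c:V\to V/V_{\mathbf a}$ is surjective for every scalar $c$. Put $k=\dim V_{\mathbf a}$.

We build $\mathcal T$ over $\Sigma\times\mathbb C^n$ by choosing $F_m$ and $X_m=X|_{F_m}$ successively. Given these, form the vector bundle
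$$
\frac{\{(\xi,\eta)\in V\oplus F_m:\ \overline X\xi\equiv z_{m+1}\xi+\eta \pmod{V_{\mathbf a}}\}}
{\{(\xi,(X_m-z_{m+1})\xi):\ \xi\in F_m\}}.
$$
It has rank $k$. A choice of $(F_{m+1},X_{m+1})$ is the same as a line in this bundle with $\xi\notin F_m$, and that line is identified with $F_{m+1}/F_m$.

So $\mathcal T\to\Sigma\times\mathbb C^n$ is a tower of open subsets of projective bundles, whose tautological classes are the $u_i$. The same holds for each fibre $\mathcal T_z\to\Sigma$. The pure part of $H^*_{B_{\mathbf a}}(\Sigma)$ is the image of $\mathbb C[x]$, so part 1 follows.

For part 2, let $q:\mathcal T\to\Sigma$ and $q_0:\mathcal T_0\to\Sigma$ be the projections. They are smooth, so the stalks of the natural map $q_{0!}q_0^!\mathbb C\to q_!q^!\mathbb C$ are the maps on homology of the fibres. It suffices to show that these are isomorphisms.

Fix $\overline X\in\Sigma$. By Brunovský's normal form [Br70], it has a nilpotent lift $X_0$ with a Jordan basis whose chains begin at a basis of $V_{\mathbf a}$. Let $\theta(t)$ act by $t^c$ on $X_0^cV_{\mathbf a}$. The action
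$$X\longmapsto t\,\theta(t)^{-1}X\theta(t)$$
contracts the affine space $X_0+\operatorname{Hom}(V,V_{\mathbf a})$ to $X_0$.

This action lifts to $q^{-1}(\overline X)$ and $q_0^{-1}(\overline X)$, which are proper over that affine space. Hence, for both varieties, the inclusion of the Springer fibre of $X_0$ is an isomorphism on homology. ∎

**5.4** We recall some Springer theory; see [Lu95, Ka15]. Let $\mathbf S$ be the direct image of the constant sheaf along $\widetilde{\mathfrak g}_B\to\mathfrak g$, restricted to the nilpotent cone. Then
$$\operatorname{Ext}_G^*(\mathbf S,\mathbf S)=A,\qquad\mathbf S=\bigoplus_\lambda V_\lambda\otimes\mathrm{IC}_\lambda,$$
where $\mathrm{IC}_\lambda$ is a shift of the intersection complex of the orbit $O_\lambda$ of $e_\lambda$. The stalks and costalks of $\mathbf S$ lie in even degrees. The centraliser $G_\lambda$ of $e_\lambda$ is connected.

Let $i_\lambda$ be the inclusion of $O_\lambda$, and put $K_\lambda=H_G^*(O_\lambda,i_\lambda^!\mathbf S)$. This $A$-module is even, and free over $H^*_{G_\lambda}(\mathrm{pt})$. By considering supports, it contains $V_\kappa$ only for $\kappa\ge\lambda$.

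By parity, restriction to $O_\lambda$ maps $\operatorname{Ext}^*_G(\mathrm{IC}_\lambda,\mathbf S)\cong A\otimes_{\mathbb CW}V_\lambda$ onto $K_\lambda$. So $K_\lambda$ is generated by one copy of $V_\lambda$. It follows that
$$\dim\operatorname{Hom}_A(K_\lambda,E_\nu)\le\delta_{\lambda\nu}.\tag{5}$$
Indeed, a non-zero map forces $V_\lambda$ to occur in $E_\nu$, so $\lambda\ge\nu$. Its image contains the socle $V_\nu$, so $\nu\ge\lambda$. Finally, $V_\nu$ occurs only once in $E_\nu$.

Put $Q_{\mathbf a}:=H_G^*(\widetilde Z_0)$, with the Springer action of $A$. The map $\mathbb C[x,u]\to Q_{\mathbf a}$ is $A$-linear, where $W$ fixes the $x_i$.

**Proposition 5.4.** *The map $\mathbb C[x,u]\to Q_{\mathbf a}$ is surjective, and $\dim\operatorname{Hom}_A(Q_{\mathbf a},E_\nu)\le N_{\mathbf a}(\nu)$.*

*Proof.* The smooth variety $\widetilde Z_0$ is stratified by the spaces
$$G\times^{G_\lambda}\bigl(\operatorname{Hess}^\circ_{\mathbf a}(e_\lambda)\times\mathcal B_\lambda\bigr),$$
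where $\mathcal B_\lambda$ is the Springer fibre. Both factors are paved by affine spaces, so every stratum has even, pure equivariant Borel–Moore homology. Hence $Q_{\mathbf a}$ is pure, and surjectivity follows from Lemma 5.3(1).

By proper base change, $Q_{\mathbf a}$ is the equivariant cohomology of $f^*\mathbf S$. Filter it by supports in preimages of closed unions of orbits. Since $f$ is smooth, $f^*$ commutes with $!$-restriction. So the contribution of $O_\lambda$ is
$$
H_G^*\bigl(f^{-1}O_\lambda,f^*i_\lambda^!\mathbf S\bigr)\cong H^*_{G_\lambda}\bigl(\operatorname{Hess}^\circ_{\mathbf a}(e_\lambda)\bigr)\otimes_{H^*_{G_\lambda}(\mathrm{pt})}K_\lambda\cong K_\lambda^{\oplus N_{\mathbf a}(\lambda)}.
$$
Here we have used Lemma 5.2 and Poincaré duality. These modules are even, so the connecting maps vanish and they are the subquotients of a filtration of $Q_{\mathbf a}$. Now apply (5). ∎

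**5.5** Let $T$ be the diagonal torus, and fix a diagonal matrix $s$ with distinct entries. The variety $\operatorname{Hess}_{\mathbf a}(s)$ is smooth and projective [DPS92]. Put $\mathsf H_{\mathbf a}=H_T^*(\operatorname{Hess}_{\mathbf a}(s))$, and write $u_i$ for the equivariant parameters.

At the fixed point $wB_{\mathbf a}$ the class $x_i$ restricts to $u_{w(i)}$. We write the restriction of a class to that point as a polynomial $\phi_w(x)$. The description of equivariant cohomology by fixed points and invariant curves [GKM98] then reads
$$
\mathsf H_{\mathbf a}=\bigl\{(\phi_w)_{w\in W}:\ \phi_w\equiv\phi_{w(ij)}\bmod(x_i-x_j)\ \text{ whenever }|b_i-b_j|<1\bigr\}.\tag{6}
$$
Here $w(ij)$ is the product of $w$ with the transposition $(ij)$.

Let $\partial_{\mathbf a,m}\subseteq\operatorname{Hess}_{\mathbf a}(s)$ be the closed subset where $gV_{\mathbf a}$ lies in the $m$th coordinate hyperplane. It is a union of Białynicki-Birula cells for a regular cocharacter giving $\epsilon_m$ the smallest weight, so it is paved by affine spaces. Let $\mathsf H_{\mathbf a,m}\subseteq\mathsf H_{\mathbf a}$ be the image of its equivariant Borel–Moore homology.

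**Corollary 5.5.** *The map $\mathbb C[x,u]\to\mathsf H_{\mathbf a}/\sum_m\mathsf H_{\mathbf a,m}$ is surjective and factors through $Q_{\mathbf a}$.*

*Proof.* The complement of $\bigcup_m\partial_{\mathbf a,m}$ is $\operatorname{Hess}^\circ_{\mathbf a}(s)$. By [De74, Corollaire 8.2.8], the quotient in question is therefore the pure part of
$$H_T^*(\operatorname{Hess}^\circ_{\mathbf a}(s))=H_G^*(\widetilde Z_s).$$
Surjectivity is now Lemma 5.3(1). A polynomial which vanishes in $Q_{\mathbf a}$ vanishes in $H^*_G(\widetilde Z)$ by Lemma 5.3(2), and hence in $H_G^*(\widetilde Z_s)$. ∎

## 6. A filtration from an affine Springer fibre

**6.1** Order $\mathbb Z^n_{\ge0}$ by the value of $\|b\|^2=\sum_i(a_i-i/n)^2$, breaking ties arbitrarily. Each element has finitely many predecessors. This section proves the following.

**Proposition 6.1.** *The module $\overline{\mathsf B}$ has an exhaustive increasing filtration by $A$-submodules, indexed by $\mathbb Z^n_{\ge0}$, whose subquotient at $\mathbf a$ is a quotient of $Q_{\mathbf a}$.*

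Use $x,y$ as coordinates on each $\Gamma_w$. Then $\mathsf B$ is a subring of
$$
\mathsf G:=\bigl\{(f_w)_{w\in W}:\ f_w\in\mathbb C[x,y],\ f_w\equiv f_{w(ij)}\bmod(x_i-x_j,\,y_i-y_j)\ \text{ for all }i\ne j\bigr\}.
$$
Let $\mathsf G_{\le\mathbf a}$ consist of the tuples involving only monomials $y^{\mathbf c}$ with $\mathbf c\le\mathbf a$, and define $\mathsf G_{<\mathbf a}$ likewise. These subspaces are stable under $A$ and $\mathbb C[x]$. For $f\in\mathsf G_{\le\mathbf a}$, let $\operatorname{lt}_{\mathbf a}(f)$ be the tuple of coefficients of $y^{\mathbf a}$.

**Lemma 6.2.**

1. $\operatorname{lt}_{\mathbf a}(\mathsf G_{\le\mathbf a})\subseteq\mathsf H_{\mathbf a}$.
2. $\operatorname{lt}_{\mathbf a}(v_m\mathsf G\cap\mathsf G_{\le\mathbf a})\supseteq\mathsf H_{\mathbf a,m}$ *for every $m$.*

*Proof of part 1.* Suppose that $|b_i-b_j|<1$. Adding $r(\epsilon_i-\epsilon_j)$ to $\mathbf a$, for a non-zero integer $r$, changes $\|b\|^2$ by $2r(b_i-b_j+r)>0$. So no other monomial of $f\in\mathsf G_{\le\mathbf a}$ becomes equal to $y^{\mathbf a}$ on setting $y_i=y_j$. The congruences defining $\mathsf G$ therefore imply those in (6). ∎

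**6.2** For part 2 we use an affine Springer fibre, following [GKM04, CM21]. Let $\mathcal F$ be the space of complete chains of $\mathbb C[[t]]$-lattices
$$V[[t]]\supseteq L_0\supset L_1\supset\dots\supset L_n=tL_0$$
which are stable under $ts$. It is a disjoint union of projective varieties.

Its $T$-fixed points are indexed by pairs $(w,\mathbf a)\in W\times\mathbb Z^n_{\ge0}$. At the point $(w,\mathbf a)$, the lattice $L_j$ is spanned by the vectors $t^{a_i+1}\epsilon_{w(i)}$ for $i\le j$ and $t^{a_i}\epsilon_{w(i)}$ for $i>j$. The element $t^cE_{w(j)w(i)}$ preserves this chain exactly when $c\ge b_j-b_i$.

Let $\mathcal F_{\mathbf a}$ be the intersection of $\mathcal F$ with the $G[[t]]$-orbit containing the points $(w,\mathbf a)$. We need three properties of these strata.

**(a)** *The union $\mathcal F_{\le\mathbf a}$ of the strata up to $\mathbf a$ is closed.* The fixed point $(w,\mathbf a)$ corresponds to the alcove containing $wb$. The Bruhat order is generated by reflections moving an alcove away from the fundamental one. Such a reflection increases $\|b\|^2$ unless it fixes the origin, in which case it preserves $\mathbf a$.

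**(b)** *The stratum $\mathcal F_{\mathbf a}$ is a $T$-equivariant iterated affine space bundle over $\operatorname{Hess}_{\mathbf a}(s)$.* This is the theorem of [GKM06] applied to $ts$. In particular $\mathcal F_{\mathbf a}$ is smooth.

The tangent space of the orbit at $(w,\mathbf a)$ has basis $t^cE_{w(j)w(i)}$ with $0\le c<b_j-b_i$. The tangent space of $\mathcal F_{\mathbf a}$ is the kernel of $\operatorname{ad}(ts)$ on this space, and so has exactly one weight $x_j-x_i$ for each pair with $b_j>b_i$. Its Euler class is therefore
$$\pm\Delta(x),\qquad\Delta(x)=\prod_{i<j}(x_i-x_j),$$
with a sign independent of $w$.

**(c)** *Let $\tau_m$ multiply the $m$th coordinate by $t$. Then $\tau_m\mathcal F\cap\mathcal F_{\mathbf a}$ is the preimage of $\partial_{\mathbf a,m}$.* Indeed $\tau_m\mathcal F$ is the closed subset of $\mathcal F$ where $L_0\subseteq\tau_mV[[t]]$, and the image of $L_0$ in $V$ is $gV_{\mathbf a}$.

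**6.3** *Proof of Lemma 6.2(2).* Let $\gamma$ be a $T$-equivariant Borel–Moore class supported on finitely many connected components of $\mathcal F$. By localisation, $\gamma=\sum\gamma_{w,\mathbf c}[(w,\mathbf c)]$ with $\gamma_{w,\mathbf c}\in\mathbb C(u)$. Define a rational function on each $\Gamma_w$ by
$$f(\gamma)_w=\Delta(x)\sum_{\mathbf c}\gamma_{w,\mathbf c}\,y^{\mathbf c}.$$
On $\Gamma_w$ we have $\Delta(x)=\operatorname{sgn}(w)\Delta(u)$ and $y^{\mathbf c}=v^{w\mathbf c}$. In particular $f(\tau_{m*}\gamma)=v_mf(\gamma)$.

We claim that $f(\gamma)\in\mathsf G$. By (b), poles can occur only along the roots $\alpha=u_l-u_{l'}$. Also by (b), the fixed locus of $\ker\alpha$ in $\mathcal F$ has dimension at most one. Its irreducible curves are stable under $T$ and under loop rotation. So they are the standard projective lines joining fixed points $(w,\mathbf c)$ and $(s_\alpha w,\mathbf c')$, where $s_\alpha w\mathbf c'-w\mathbf c\in\mathbb Z\alpha$.

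After localising at the prime ideal $(\alpha)$, the class $\gamma$ is a combination of fixed points and of the classes of these lines, namely
$$\pm\alpha^{-1}\bigl([(w,\mathbf c)]-[(s_\alpha w,\mathbf c')]\bigr).$$
A fixed point contributes a multiple of $\alpha$ to $f(\gamma)$. A line contributes the same multiple of $\Delta(u)/\alpha$ to the components $w$ and $s_\alpha w$, times $v^{w\mathbf c}$ and $v^{s_\alpha w\mathbf c'}$ respectively.

In both cases there is no pole along $\alpha$, and the two components agree modulo $(u_l-u_{l'},v_l-v_{l'})$. The quotient by this ideal is a domain, so the congruence holds before localisation. The claim follows.

Now take $\phi\in\mathsf H_{\mathbf a,m}$. By (b) and (c), its pullback to $\mathcal F_{\mathbf a}$ is dual to a class supported on $\tau_m\mathcal F\cap\mathcal F_{\mathbf a}$. Every $\tau_m\mathcal F\cap\mathcal F_{\mathbf c}$ has even equivariant Borel–Moore homology, so this class extends to $\tau_m\mathcal F\cap\mathcal F_{\le\mathbf a}$.

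The image of the extension in $\mathcal F$ has the form $\tau_{m*}\gamma$, and $f(\tau_{m*}\gamma)$ lies in $v_m\mathsf G\cap\mathsf G_{\le\mathbf a}$. The localisation formula on the smooth open subset $\mathcal F_{\mathbf a}$ of $\mathcal F_{\le\mathbf a}$, together with (b), gives $\operatorname{lt}_{\mathbf a}f(\tau_{m*}\gamma)=\pm\phi$. ∎

**6.4** *Proof of Proposition 6.1.* The map $\operatorname{lt}_{\mathbf a}$ is $\mathbb C[x,u]$-linear, has kernel $\mathsf G_{<\mathbf a}$, and sends $y^{\mathbf a}$ to $1$. By Lemma 6.2 and the surjectivity in Corollary 5.5, its image is $\mathsf H_{\mathbf a}$.

Filter $\mathsf G/(v)$ by the images of the $\mathsf G_{\le\mathbf a}$. By Lemma 6.2(2), the subquotient at $\mathbf a$ is a quotient of $\mathsf H_{\mathbf a}/\sum_m\mathsf H_{\mathbf a,m}$. Consider the $A$-linear map $h\mapsto hy^{\mathbf a}$ from $\mathbb C[x,u]$ to this subquotient. By Corollary 5.5 it is surjective and factors through $Q_{\mathbf a}$.

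In particular $\mathsf G=\mathsf B+(v)\mathsf G$. Induction on the degree in $y$ gives $\mathsf G=\mathsf B$, which completes the proof. ∎

## 7. Proof of the main theorem

**7.1** We first determine the fibres over $\mathbb C$.

**Theorem 7.1.** *If $\nu=\mu^t$ then $\overline R(e_\mu)\cong D_\nu$ as $W$-modules. Consequently $\dim\mathcal C_{P,\mathbb C}(e_\mu)=\dim D_\nu^{W_P}$ for every $P$.*

*Proof.* Apply in turn Lemma 4.2, Proposition 6.1, Proposition 5.4 and Lemma 5.2:
$$
\dim\overline R(e_\mu)\le\dim\operatorname{Hom}_A(\overline{\mathsf B},E_\nu)
\le\sum_{\mathbf a}\dim\operatorname{Hom}_A(Q_{\mathbf a},E_\nu)
\le\sum_{\mathbf a}N_{\mathbf a}(\nu)=d(\nu).
$$
By Lemma 4.1, $\overline R(e_\mu)$ contains $D_\nu$, which has dimension $d(\nu)$. This proves the first assertion. The second follows from Proposition 3.3. ∎

**7.2** We now reduce modulo $p$. The groups $H^i(\widetilde{\mathfrak g}_{P,\mathbb Z},\Omega^j)$ are finitely generated $\mathbb Z[\mathfrak{gl}_n]$-modules. By generic freeness they are all flat over $\mathbb Z$ after inverting finitely many primes, and then their formation commutes with base change.

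So for large $p$ the vanishing in Proposition 3.3 holds over $\Bbbk$. Moreover $\mathcal C_{P,\Bbbk}(e_\mu)$ and $\mathcal C_{P,\mathbb C}(e_\mu)$ are base changes of a single finitely generated abelian group. They have the same dimension once $p$ is prime to its torsion.

There are only finitely many pairs $(P,\mu)$ for the groups $GL_l$ with $l\le n$. Choose $\Pi(n)\ge\max(n^2,2)$ larger than all the primes excluded for these pairs. For $p>\Pi(n)$ and nilpotent $\chi\in\mathcal S_\nu$, Proposition 2.1 and Theorem 7.1 give
$$\dim Z(U_{\chi,\mathbf m})=\dim D_\nu^{W_P}.\tag{7}$$

**7.3** The average of $\operatorname{sgn}(w)q^{\operatorname{cyc}(w)}$ over $S_k$ is $\binom qk$. By (2), the invariants of a Young subgroup $\prod_cS_{k_c}$ in $\mathrm{DR}_l$ therefore have dimension
$$\frac1{l+1}\prod_c\binom{l+1}{k_c}.$$
The double cosets $W_P\backslash W/S_\nu$ are indexed by the matrices $(k_{ic})$ of Theorem 1.1(2). That part of the theorem now follows from (7) and Mackey's formula.

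Summing over $\mathbf m$ removes the condition on the column sums. Vandermonde's identity, applied to each row, gives $\dim Z(U_\chi(\mathfrak g_\Bbbk))=c_p(\nu)$ for nilpotent $\chi$. By (2.1) the same holds for every $\chi$. ∎

## 8. Sheets and finite $W$-algebras

**8.1** Assume that $p>\Pi(n)$. For an ideal $I$ of the $p$-centre $Z_0$, let $U_I=U(\mathfrak g_\Bbbk)/IU(\mathfrak g_\Bbbk)$ be the central reduction studied in [To15].

**Corollary 8.1.** *Let $I$ be a radical ideal whose zero set lies in a single sheet $\mathcal S_\nu$. Then $Z(U_I)$ is a projective $Z_0/I$-module of rank $c_p(\nu)$. For every $\chi$ in the zero set, the natural map*
$$Z(U_I)\otimes_{Z_0}\Bbbk_\chi\longrightarrow Z(U_\chi(\mathfrak g_\Bbbk))$$
*is an isomorphism of algebras.*

*Proof.* The centre is the kernel of $U_I\to U_I^{\oplus n^2}$, $z\mapsto([E_{ij},z])_{i,j}$. This is a map of free $Z_0/I$-modules of finite rank. By Theorem 1.1 it has the same rank at every closed point. As $Z_0/I$ is reduced, its cokernel is projective. Hence its kernel is a direct summand and commutes with base change. ∎

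The same argument applies over $\mathcal S_\nu$ itself, with its reduced structure. So the algebras $Z(U_\chi(\mathfrak g_\Bbbk))$ are the fibres of a vector bundle of algebras on the sheet. Semisimple elements are dense in $\mathcal S_\nu$. By (2.1), every such centre is therefore a flat degeneration of
$$\bigotimes_iZ\bigl(U_0(\mathfrak{gl}_{\nu_i})\bigr).$$
This extends the theorem of [MR99] from the regular sheet to all sheets. For non-regular $\chi$ some central elements do not lift to the centre of $U(\mathfrak g_\Bbbk)$ [To16], but all of them extend along the sheet near $\chi$.

**8.2** Finally, let $e$ be nilpotent of Jordan type $\mu$, with corresponding linear form $\chi$. Premet's Morita theorem [Pr02] presents $U_\chi(\mathfrak g_\Bbbk)$ as a matrix algebra over the restricted finite $W$-algebra $U^{[p]}(\mathfrak g_\Bbbk,e)$. The two algebras therefore have the same centre.

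**Corollary 8.2.** *The centre of $U^{[p]}(\mathfrak g_\Bbbk,e)$ has dimension*
$$\prod_i\frac1{\mu^t_i+1}\binom{(\mu^t_i+1)p}{\mu^t_i},$$
*and the centres of its blocks have the dimensions given in Theorem 1.1(2) with $\nu=\mu^t$.* ∎
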